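\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bk}{\mathbf k}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\bb}{\mathbf b}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fG}{\mathfrak G}
\newcommand{\sep}{\mathrm{sep}}
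\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title[Covers of Tori in Positive Characteristic]{Degeneracy of Integral Points on Ramified Covers of Tori in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a function field and let $f\in K[X_1,\ldots,X_n,Y]$ define a ramified cover of $\bG_m^n$. We study two problems:
\begin{itemize}
\item[(A)] Describe the $S$-unit points $u$ such that $f(u,Y)$ has a root in $K$.
\item[(B)] Fix $\gamma\in(K^*)^n$ and describe the integers $m$ such that $f(\gamma^m,Y)$ has a root in $K$.
\end{itemize}
The Lang--Vojta conjecture predicts that the points in (A) are not Zariski dense. In characteristic $p$ this fails. We prove that Frobenius is responsible for the failure: all these points satisfy a multiplicative relation whose exponents are sums of boundedly many powers of $p$. At the other $S$-unit points we bound the discriminant of every root from below, in the spirit of Vojta's conjecture. The results hold in all dimensions and for all separable covers, including wildly ramified ones. For (B) we obtain a nonlinear version of Derksen's Skolem--Mahler--Lech theorem, and with it a strong form of Pisot's $d$-th root conjecture in characteristic $p$.
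\end{abstract}

\maketitle

\section{Introduction}

We fix a prime $p$ and an algebraically closed field $k$ of characteristic $p$. Let $K$ be the function field of a smooth projective curve over $k$, let $S$ be a finite set of places of $K$, and let $\cO_S$ be the ring of $S$-integers. For $z\in K^*$, we write $\deg z$ and $\deg_s z$ for the degree and the separable degree of $z$ as a map to $\mathbb P^1$; both are $0$ if $z\in k$. For a finite separable extension $L/K$, we write $\delta(L/K)$ for the degree of the different divided by $[L:K]$. We use the notation $u^a=u_1^{a_1}\cdots u_n^{a_n}$ and $|a|=\max|a_i|$ for $a\in\Z^n$, and $u^m=(u_1^m,\ldots,u_n^m)$ for $m\in\Z$.

Let $f\in K[X,Y]$, where $X=(X_1,\ldots,X_n)$. \emph{We always assume that $f$ has positive degree in $Y$ and is separable as a polynomial in $Y$ over $K(X)$.} Then $f$ defines a cover of $\bG_m^n$, and the following problems ask for its integral points.
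\begin{itemize}
\item[(A)] Describe the $u\in(\cO_S^*)^n$ such that $f(u,Y)$ has a root in $K$.
\item[(B)] Fix $\gamma\in(K^*)^n$ and describe the $m\in\Z$ such that $f(\gamma^m,Y)$ has a root in $K$.
\end{itemize}
Covers that acquire a section after an isogeny have plenty of integral points and must be excluded. So we consider two conditions.
\begin{itemize}
\item[(NR)] For every $m\geq1$, the polynomial $f(X^m,Y)$ has no root in $\bar K(X)$.
\item[(PB)] For every $m\geq1$, the polynomial $f(X^m,Y)$ is irreducible over $\bar K(X)$.
\end{itemize}
The second is Zannier's pull-back condition \cite{Za10}.

Under (NR), the Lang--Vojta conjecture predicts in characteristic zero that the points in Problem (A) are not Zariski dense, apart from constant families. Over function fields of characteristic zero this has been studied for surfaces by Corvaja--Zannier \cite{CZ08,CZ13a} and Capuano--Turchet \cite{CT}, for $\cO_S=k[t,t^{-1}]$ by Fuchs--Mantova--Zannier \cite{FMZ}, and in any dimension by Guo--Nguyen--Sun--Wang \cite{GNSW}. For covers of abelian varieties, see Xie--Yuan \cite{XY} and Gao \cite{Gao}. Problem (B) contains Pisot's $d$-th root conjecture, for which we refer to \cite{Za00} and \cite{GSW}.

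In characteristic $p$, the corresponding problems for \emph{subvarieties} of tori amount to unit equations. These are well understood by work of Hrushovski \cite{Hr}, Moosa--Scanlon \cite{MS}, Derksen \cite{De}, Adamczewski--Bell \cite{AB}, and Derksen--Masser \cite{DM}. Bell and Nguyen \cite{BN} use them to study the equations $\cO[s]=\cO[t]$ and $\cO[s^m]=\cO[t^n]$ between monogenic orders. For \emph{covers}, the closest results we know are the estimates of Corvaja--Zannier \cite{CZ13b} for greatest common divisors in two variables, and the theorem of Gandini et al.\ \cite{GHM} that a dense set of subtori have irreducible preimage. The statement expected in characteristic zero is false, as the next two examples show.

\begin{example}\label{ex:1}
Let $K=k(t)$ and $S=\{0,\infty\}$. The polynomials
$$Y^2-(1+X_1)(1+X_2)\quad(p\neq2)\qquad\text{and}\qquad Y^p-Y-X_1+X_2$$
satisfy (PB). At $u=(t^m,t^{mp^e})$ they have the roots $(1+t^m)^{(p^e+1)/2}$ and $-\sum_{i<e}t^{mp^i}$, respectively. These points fill infinitely many subtori, so they are Zariski dense.
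\end{example}

\begin{example}\label{ex:2}
Let $p$ be odd, let $1\leq r<p$, let $\gamma=(t,t+1,\ldots,t+r)$, and let
$$f=Y^2-\sum_{c=0}^r(-1)^{r-c}\binom rc X_c .$$
Then $f$ satisfies (PB). If $m=p^{e_1}+\cdots+p^{e_r}$, then $(t+c)^m=\prod_i(t^{p^{e_i}}+c)$ is monic of degree $r$ in $c\in\bF_p$. Hence $f(\gamma^m,Y)=Y^2-r!$, which has a root in $k$.
\end{example}

The following notion covers both phenomena.

\begin{definition}
A point $u\in(K^*)^n$ satisfies a \emph{Frobenius relation of complexity $N$} if
$$u^{p^{e_1}a_1+\cdots+p^{e_N}a_N}=\alpha_1^{p^{e'_1}}\cdots\alpha_N^{p^{e'_N}}$$
for some integers $e_i,e'_i\geq0$, some $\alpha_i\in K^*$ with $\deg\alpha_i\leq N$, and some $a_i\in\Z^n$ with $|a_i|\leq N$ and $\sum_i p^{e_i}a_i\neq0$. We also put
$$\mu_N(u)=\min\{\deg_s(\alpha u^a):\ \alpha\in K^*,\ \deg\alpha\leq N,\ 0<|a|\leq N\}.$$
\end{definition}

If $u$ satisfies no such relation, then $\mu_N(u)\geq1$. Our first main result concerns Problem (A).

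\begin{theorem}\label{thm:A}
For every $\Delta$ there is an $N$, depending only on $p$ and $\Delta$, with the following property. Suppose that $n$, $|S|$, the genus of $K$, the degree of $f$, and the degrees of the coefficients of $f$ are at most $\Delta$. Let $u\in(\cO_S^*)^n$ satisfy no Frobenius relation of complexity $N$. Then $f(u,Y)$ is separable of degree $\deg_Yf$, and the following hold.
\begin{itemize}
\item[(a)] If $f$ satisfies \textup{(NR)}, then every root $y$ of $f(u,Y)$ satisfies
$$\delta(K(y)/K)\geq\mu_N(u)/N.$$
In particular, $f(u,Y)$ has no root in $K$.
\item[(b)] If $f$ satisfies \textup{(PB)}, then $f(u,Y)$ is irreducible over $K$, and indeed over every finite separable extension $L$ with $\delta(L/K)<\mu_N(u)/N$.
\end{itemize}
\end{theorem}

\begin{remark}
Nothing is assumed about the Galois group of $f$, the singularities of the cover, or its ramification at infinity. Example~\ref{ex:1} shows that unbounded powers of $p$ are needed on the left side of a Frobenius relation, and Example~\ref{ex:2} shows the same for the right side. Such relations are rare. In a Zariski dense group of rank $r$, they hold for $O(H^{r-1}(\log H)^{2N})$ of the roughly $H^r$ points of height at most $H$; see Section~\ref{sec:add} for the precise statement.
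\end{remark}

One consequence extends the comparison of monogenic orders in \cite{BN}, from powers of two fixed elements to roots of polynomials whose coefficients depend on units.

\begin{corollary}\label{cor:A}
Let $f(X,Y)$ and $g(X',Y)$ be monic and separable of degree at least $2$ in $Y$, and suppose that both satisfy \textup{(PB)}. There is an $N$ such that the following holds. Let $u,u'$ be $S$-unit points, and let $s,s'$ be roots of $f(u,Y)$ and $g(u',Y)$. If $(u,u')$ satisfies no Frobenius relation of complexity $N$, then $[K(s,s'):K]=\deg_Yf\cdot\deg_Yg$. In particular, $\cO_S[s]\neq\cO_S[s']$.
\end{corollary}

We turn to Problem (B). As in \cite{De}, the relevant sets of integers are the \emph{$p$-nested sets}, by which we mean sets of the form
$$\{c_1p^{e_1}+\cdots+c_rp^{e_r}:\ e_1,\ldots,e_r\geq0\},\qquad c_1,\ldots,c_r\in\Q.$$
Such a set contains $O((\log H)^r)$ integers of size at most $H$. In the next two statements the field may have any transcendence degree.

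\begin{theorem}\label{thm:B}
Let $K$ be a finitely generated field of characteristic $p$, and let $\gamma\in(K^*)^n$ have multiplicatively independent coordinates. If $f$ satisfies \textup{(NR)}, then the set of $m\in\Z$ such that $f(\gamma^m,Y)$ has a root in $K$ is contained in a finite union of $p$-nested sets. If $f$ satisfies \textup{(PB)}, the same holds for the set of $m$ such that $f(\gamma^m,Y)$ is not irreducible over $K$.
\end{theorem}

\begin{corollary}\label{cor:B}
Let $(a_m)$ be a linear recurrence sequence in a finitely generated field $K$ of characteristic $p$, and let $d\geq2$ be prime to $p$. Then at least one of the following holds.
\begin{itemize}
\item[(i)] On some infinite arithmetic progression, $(a_m)$ is the $d$-th power of a linear recurrence sequence over $\bar K$.
\item[(ii)] The set of $m$ such that $a_m$ is a $d$-th power in $K$ is contained in a finite union of $p$-nested sets.
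\end{itemize}
\end{corollary}

Both theorems give containments. We do not determine which Frobenius relations actually produce integral points. The proofs use an ultraproduct and are not effective.

The main step is Proposition~\ref{prop:descent}. It says that an algebraic function of units with small discriminant is built from roots of units, elements of smaller height, and high Frobenius powers. To prove it, we show that the invariant vector fields of the torus do not increase the size of such a function at typical places. We then apply Cartier operators on the cover, whose fixed vectors turn out to be monomials up to factors of small height. This replaces the positivity of the log canonical class used in characteristic zero. Several tools are borrowed. The use of $p^\infty$-th powers in a saturated field comes from \cite{Hr}, and orders of magnitude in an ultrapower are used in \cite{FMZ}. Lemma~\ref{lem:split} is a Wronskian argument as in \cite{BM}. Proposition~\ref{prop:gcd} uses Stepanov's method, as does \cite{CZ13b}. Our typical valuations are modelled on globally valued fields \cite{BDHS}, and the finiteness property of Cartier operators goes back to Christol \cite{Ch}.

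Section~\ref{sec:units} contains the estimates for sums of units. We prove Theorem~\ref{thm:A} and Corollary~\ref{cor:A} in Section~\ref{sec:A}, and Theorem~\ref{thm:B} and Corollary~\ref{cor:B} in Section~\ref{sec:B}. Section~\ref{sec:add} counts the points that satisfy a Frobenius relation.

\section{Sums of Units}\label{sec:units}

\subsection{Notation}
Fix a non-principal ultrafilter on $\N$ and algebraically closed fields $k_N$ of characteristic $p$. Let $\bk$ and $\bL$ be the ultraproducts of the fields $k_N$ and $k_N(t)$. The classes of sequences $z_N\in k_N(t)^{\sep}$ of bounded degree over $k_N(t)$ form a separable closure $\Omega$ of $\bL$. Algebraic closures are taken inside $\bar\Omega$.

Heights and valuations take values in the ultrapower of $\Q$. The words \emph{finite} and \emph{infinite} and the symbols $O$, $o$, $\asymp$ have their usual nonstandard meaning. The letter $q$, with or without indices, denotes a power $p^e$ in which $e\geq0$ may be infinite. Other integers are ordinary unless we say otherwise. The map $z\mapsto z^q$ is an endomorphism of $\bar\Omega$ that maps $\bk$ onto itself and commutes with $\Gal(\Omega/\bL)$. For $z\in\Omega$ we have $\bL(z^q)=\bL(z)$.

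A \emph{place} $v$ is an ultraproduct of valuations of $k_N(t)^{\sep}$ that extend normalized valuations of $k_N(t)$. It lies above a point $t(v)\in\bk\cup\{\infty\}$. We only sum functions $\varphi(v)$ that depend on the restriction of $v$ to some finite extension $L$ of $\bL$. Then $\sum_v\varphi(v)$ means the sum over the places of $L$, with weights $e_v/[L:\bL]$, where $e_v$ is the ramification index. For $z\in\Omega^*$, put
$$h(z)=\sum_v\max(0,-v(z)),$$
and let $d(z)$ be the degree of the different of $\bL(z)/\bL$ divided by $[\bL(z):\bL]$. The height extends to $\bar\Omega$ by $h(z^p)=p\,h(z)$. The quantity $d$ is subadditive on composita, and $d(z)=O(h(z)+1)$. The elements of $\Omega$ of finite height form the field
$$\bK=\bk(t)^{\sep}.$$

Let $D_r$ be the $r$-th Hasse derivative with respect to $t$, and let $\theta(z)=\sum_rD_r(z)T^r$. A \emph{constant} is an element $z$ with $\theta(z)=z$. The constants form an algebraically closed field $C\subset\Omega$, and $C\cap\bK=\bk$. An element is a constant exactly when it is a $q$-th power for some infinite $q$. For $z\notin\bk$ there is a largest $q$ such that $z$ is a $q$-th power.

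Let $\fd_z(v)$ be the absolute value of the order of $dt$ at $v$ in $\bL(z)$, increased by $1$ if $t(v)=\infty$. If $\fd_z(v)=0$, then $t-t(v)$ is a uniformizer of $\bL(z)$ at $v$. The chain rule for Hasse derivatives and the Hurwitz formula give
\begin{equation}\label{eq:D}
v(D_rz)\geq v(z)-O_r(1+\fd_z(v)),\qquad\sum_v\fd_z(v)=O(d(z)+1).
\end{equation}

Let $\cU$ be the group of $z\in\Omega^*$ that have finitely many zeros and poles and finite $d(z)$. It contains $\bK^*$. It is closed under $q$-th powers, and under taking those roots and $q$-th roots that exist in $\Omega$. Let $\cM$ be the group of $z\in\cU$ such that
$$z^q=\alpha_1^{q_1}\cdots\alpha_m^{q_m}$$
for some $m$, some $q,q_1,\ldots,q_m$, and some $\alpha_i\in\bK^*$. A tuple $x\in\cU^n$ is \emph{free} if $x^a\notin\cM$ for all nonzero $a\in\Z^n$. Every nontrivial monomial in a free tuple has infinite height.

The letter $H$ denotes a positive infinite number. We call $z$ \emph{small} if $h(z)=o(H)$. The small elements form an algebraically closed subfield of $\bar\Omega$.

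\begin{lemma}\label{lem:basic}
\textup{(a)} If $z\in\cU$, then $\theta(z)/z\in\bK[[T]]$.

\textup{(b)} If $z\in C$ and $h(z)=O(H)$, then $d(z)=o(H)$.

\textup{(c)} Given $m\in\cU$ and $q$, we can write $m=m_0m_1^q$ with $m_0,m_1\in\cU$ and $h(m_0)=O(q)$.
\end{lemma}
\begin{proof}
By \eqref{eq:D}, the element $D_rz/z$ has finitely many poles, each of finite order. This proves (a). For (b), write $z=z_1^q$ with $q$ infinite. Then $d(z)=d(z_1)=O(H/q+1)$.

For (c), write the divisor of $m$ on $\bL(m)$ as $qE+E_0$, where the coefficients of $E_0$ lie in $[0,q)$. Both $\deg E$ and the genus are finite. By Riemann--Roch there is an $m_1\in\bL(m)$ whose divisor differs from $E$ at finitely many places and by finite amounts. Take $m_0=m/m_1^q$.
\end{proof}

\subsection{Two estimates}
Both estimates rest on a lemma that shortens a sum of units.

\begin{lemma}\label{lem:split}
Let $f=z_1+\cdots+z_m$ with $z_j\in\cU$, and suppose that some ratio $z_i/z_j$ is not a constant. Then there are sums $g_i=\sum_ja_{ij}z_j$, with $a_{ij}\in\bK$, that have the following properties. Each $g_i$ has fewer than $m$ nonzero terms, $\sum_ia_{ij}=1$ for every $j$, and each $g_i$ is a $\bK$-linear combination of the $D_rf$. In particular, $v(f)\leq\min_iv(g_i)+O(1)$, uniformly in $v$.
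\end{lemma}
\begin{proof}
The series $\sigma_j=\theta(z_j)/z_j\in\bK[[T]]$ have constant term $1$ and are not all equal. So a basis $(\sigma_i)_{i\in I}$ of their $\bK$-span, chosen among them, has at least two elements. Write $\sigma_j=\sum_{i\in I}a_{ij}\sigma_i$. Comparing constant terms gives $\sum_ia_{ij}=1$. Since $a_{ij}=0$ for distinct $i,j\in I$, each $g_i$ has fewer than $m$ terms. Finally $\theta(f)=\sum_{i\in I}g_i\sigma_i$, and we can solve for the $g_i$ using finitely many coefficients. The last assertion follows from \eqref{eq:D}, since $d(f)$ is finite.
\end{proof}

\begin{proposition}\label{prop:prox}
Let $z_1,\ldots,z_m\in\cU$. Suppose that $z_i/z_j\notin\cM$ and $h(z_i/z_j)=O(H)$ for $i\neq j$. Then $f=\sum z_j$ is nonzero, and
$$v(f)=\min_jv(z_j)+o(H)\quad\text{for every place }v.$$
In particular, a free tuple is algebraically independent over $\bK$.
\end{proposition}
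\begin{proof}
We use induction on $m$, the case $m=1$ being clear. We may assume that $z_1=1$. Let $q$ be maximal such that all the $z_j$ are $q$-th powers. Their $q$-th roots are not in $\cM$ for $j\geq2$, so $H/q$ is infinite. Replacing $z_j$ by $z_j^{1/q}$ and $H$ by $H/q$, we may assume that some $z_j$ is not a constant.

Now apply Lemma~\ref{lem:split}. The induction hypothesis applies to each $g_i$, and each $z_j$ occurs in some $g_i$. Hence $f\neq0$ and $v(f)\leq\min_jv(z_j)+o(H)$. The opposite inequality is trivial.
\end{proof}

\begin{proposition}\label{prop:gcd}
Let $x\in\cU^n$ be free of height $O(H)$. Let $f_1,\ldots,f_s$ be nonzero elements of $R=\bK[x^{\pm1}]$ without a common factor. Let $\Sigma$ be a finite set of places of $\bL$ outside which the $x_i$ and the nonzero coefficients of the $f_i$ are units. Then
$$\sum_{v\notin\Sigma}\min_iv(f_i)=o(H).$$
\end{proposition}
\begin{proof}
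By Proposition~\ref{prop:prox}, $R$ is a Laurent polynomial ring, and we may enlarge $\Sigma$ by finitely many places.

We first show that the $f_i$ have only $o(H)$ common zeros. Let $I=(f_1,\ldots,f_s)$. We may assume that $I\neq R$, so $n\geq2$. Let $R_E$ be the space of Laurent polynomials of degree at most $E$ in the $x_i^{\pm1}$. It is stable under the $D_r$, it has dimension $\gg E^n$, and its image in $R/I$ has dimension $O(E^{n-2})$. The sets
$$W_j=\{P\in R_E:\ D_rP\in I\text{ for }0\leq r<j\}$$
are $\bK$-subspaces, and $D_j\colon W_j\to R/I$ is $\bK$-linear with kernel $W_{j+1}$. Hence $W_j$ contains some $P\neq0$ for some $j\gg E^2$. Outside finitely many places, $P$ vanishes to order at least $j$ at each common zero of the $f_i$. Since $h(P)=O(EH)$, there are $O(H/E)$ common zeros. The implied constant is independent of $E$, so the claim follows.

We now use induction on the multiset formed by the numbers of terms of the $f_i$. Replacing one member of a multiset by finitely many smaller numbers can be done only finitely often. If some $f_i$ is a monomial, there is nothing to prove. Divide each $f_i$ by one of its terms.

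Suppose that all the terms are now constants. Since $C\cap\bK=\bk$, the group they generate has, modulo $\bk^*$, a basis $w$ that is a free tuple. The $f_i$ lie in $\bk[w^{\pm1}]$ and have no common factor there. Let $q$ be maximal such that $w$ consists of $q$-th powers. Replace $x$ by $w^{1/q}$, each $f_i$ by $f_i^{1/q}$, and $H$ by the infinite number $H/q$. The multiset does not change, and some term is no longer a constant.

We may therefore apply Lemma~\ref{lem:split} to one of the $f_i$, and replace it by the resulting sums $g$. The new family has no common factor, so the induction hypothesis applies to it. At each of the $o(H)$ common zeros of the old family, the old minimum exceeds the new one by at most $O(1)$. This proves the proposition.
\end{proof}

\section{Proof of Theorem~\ref{thm:A} and Corollary~\ref{cor:A}}\label{sec:A}

\subsection{Notation and the main step}
Fix $H$, and let $\Omega_H$ be the field of all $z\in\Omega$ with $d(z)=o(H)$. Let $x$ be a free tuple of height $O(H)$ and let $\bb\in\{\bk,\bK\}$. We write $Z_{\bb}(x)$ for the algebraic closure of the field generated over $\bb$ by the small monomials in $x$.

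\begin{definition}
Let $J$ be a finite index set containing $0$. Put $\bb_0=\bK$ and $\bb_j=\bk$ for $j\neq0$. An \emph{adapted system} consists of possibly empty tuples $x_j=(\xi_j,w_j)$, for $j\in J$, such that:
\begin{itemize}
\item[(i)] the concatenation $x$ of the $x_j$ is free and has height $O(H)$;
\item[(ii)] the entries of $w_j$ are constants;
\item[(iii)] no nontrivial monomial in $\xi_j$ lies in $\bb_j^*C^*$.
\end{itemize}
\end{definition}

For any free tuple $x_j$, the monomials that lie in $\bb_j^*C^*$ form a saturated sublattice. So (ii) and (iii) can be arranged by changing the basis of monomials and dividing by elements of $\bb_j^*$.

Given an adapted system, let $\bar A_j$ be the algebraic closure of $\bb_j(x_j)$. Let $B_j\subseteq\bar A_j$ be the perfect field generated by $Z_{\bb_j}(x_j)$, the algebraic closure of $\bk(w_j)$, and all the roots of the entries of $x_j$. By Lemma~\ref{lem:basic}(b), the group $\Gal(\Omega/\Omega_H)$ fixes $B_j$.

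\begin{proposition}\label{prop:descent}
The map $\Gal(\Omega/\Omega_H)\to\prod_j\Gal(\bar A_j/B_j)$ is surjective.
\end{proposition}

The fields $\bar A_j$ are algebraically independent over $\bk$, hence linearly disjoint. By Galois theory it is enough to prove that every $y\in\Omega_H$ in their compositum lies in the compositum of the $B_j$. We may replace $y$ by $y^{p^e}$.

It is convenient to work with countable fields. Let $\kappa\subset\bk$ be a countable algebraically closed field, and put $\cK=\kappa(t)^{\sep}$. We take $\kappa$ so large that each entry $z$ of $x$ has its zeros and poles above $\kappa\cup\{\infty\}$ and satisfies $\theta(z)/z\in\cK[[T]]$. Put $\eta_0=(t,\xi_0)$, and $\eta_j=\xi_j$ for $j\neq0$. Define
$$C_j=\overline{\kappa(w_j)},\qquad F_j=C_j(\eta_j),\qquad A_j=F_j^{\sep},\qquad F=\prod_jF_j,\qquad\cF=F^{\sep},$$
where products of fields denote composita. The field $\cF$ is countable and stable under the $D_r$, and its elements have height $O(H)$. We have $F\subset\Omega_H$. After enlarging $\kappa$, we may assume that
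$$y\in\Omega_H\cap\prod_jA_j.$$

The group $\prod_j\Gal(A_j/F_j)$ is the Galois group of $\prod_jA_j$ over $F$. Let $Y_j\subset A_j$ be the fixed field of the stabilizer of $y$ in the $j$-th factor. Then $Y_j/F_j$ is finite, and
\begin{equation}\label{eq:Y}
y\in\prod_jY_j,\qquad Y_j\subseteq F_j(y)\prod_{i\neq j}A_i.
\end{equation}
We must show that $Y_j\subseteq B_j$.

Each entry $z$ of $\eta_j$ defines an \emph{Euler derivation} $\partial=z\,\partial/\partial z$ of $F$, which extends to $\cF$. It preserves $Y_j$, kills $A_i$ for $i\neq j$, and satisfies $\partial^p=\partial$. If $z\neq t$, then $\partial$ commutes with every $D_r$. Indeed, this holds on $\cK F$ by the choice of $\kappa$, and it passes to separable extensions.

\subsection{Typical valuations}
Call a nonnegative function $\varphi$ on places \emph{negligible} if $\sum_v\varphi(v)=o(H)$. Let $\cN$ be a countable family of negligible functions that contains the following:
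\begin{itemize}
\item[(N1)] for each $a\in\kappa\cup\{\infty\}$, the indicator function of the places above $a$;
\item[(N2)] for each such $a$ and each nonzero $f\in\cK[x^{\pm1}]$, the function supported above $a$ whose value is $v(f)$ minus the least valuation of a term of $f$;
\item[(N3)] for all coprime $f,g\in\cK[x^{\pm1}]$, the function $\min(v(f),v(g))$, set to zero on a finite set $\Sigma$ as in Proposition~\ref{prop:gcd} lying above $\kappa\cup\{\infty\}$;
\item[(N4)] the functions $\fd_z$ for $z\in\cF\cap\Omega_H$.
\end{itemize}
These are negligible by Propositions~\ref{prop:prox} and~\ref{prop:gcd} and by \eqref{eq:D}.

Suppose that $v$ is a place and that $\rho>0$ is not infinitesimal. Suppose also that $v(z)=O(\rho)$ for all $z\in\cF^*$, and that $\varphi(v)=o(\rho)$ for all $\varphi\in\cN$. Then the standard part $\nu$ of $v/\rho$ is a real valuation of $\cF$. We call it \emph{typical}.

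\begin{lemma}\label{lem:typical}
\textup{(a)} If $z\in\cF$ and $\nu(z)\geq0$ for every typical $\nu$, then $z$ is small.

\textup{(b)} A typical $\nu$ is trivial on $\cK$. On $\cK[x^{\pm1}]$, either $\nu$ is monomial, meaning that $\nu(f)$ is the least valuation of a term of $f$, or $\nu$ is a positive multiple of $\ord_g$ for an irreducible $g$. If $\rho$ is finite, then $\nu$ is trivial on the monomials.
\end{lemma}
\begin{proof}
(a) Suppose that $z$ is not small, and put $\psi(v)=\max(0,-v(z))$. Enumerate $\cF^*$ as $z_1,z_2,\ldots$, and choose ordinary numbers $R_i$ with $\sum_v|v(z_i)|\leq2^{-i-1}R_i\,h(z)$. Take finitely many indices $i$, finitely many $\varphi\in\cN$, and an ordinary $M$. Then the function
$$\sum_i|v(z_i)|/R_i+M\sum_\varphi\varphi(v)$$
has a smaller sum than $\psi$, so it is less than $\psi(v)$ at some place. By countable saturation there is one place $v$ such that $\psi(v)>0$, $|v(z_i)|\leq R_i\psi(v)$ for all $i$, and $\varphi(v)=o(\psi(v))$ for all $\varphi\in\cN$. Taking $\rho=\psi(v)$ gives a typical $\nu$ with $\nu(z)=-1$.

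(b) If $t(v)\in\kappa\cup\{\infty\}$, then $\rho$ is infinite by (N1). So $\nu$ is trivial on $\cK$, and it is monomial by (N2). Otherwise $v$ is trivial on $\cK$ and on the monomials. By (N3), the centre of $\nu$ in $\cK[x^{\pm1}]$ does not contain two coprime elements, so it is zero or a principal prime ideal.
\end{proof}

We record what happens in the second case of (b). Put $\kappa_0=\cK$ and $\kappa_j=\kappa$ for $j\neq0$. Suppose that $\nu$ is a multiple of $\ord_g$ and is nontrivial on $A_j$. Then $g$ divides a nonzero element of $\kappa_j[x_j^{\pm1}]$. Up to a unit, we therefore have
\begin{equation}\label{eq:g}
g\in\kappa_j[x_j^{\pm1}],\quad\text{and $\nu$ is trivial on $A_i$ for $i\neq j$.}
\end{equation}

Call an additive map $\phi$ \emph{contracting} on a field if $\nu(\phi z)\geq\nu(z)$ for all $z$ in that field. The heart of the proof is the following statement.

\begin{proposition}\label{prop:euler}
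Let $\nu$ be typical and let $j\in J$. Then one of the following holds.
\begin{itemize}
\item[(I)] The Euler derivations are contracting on $Y_j$.
\item[(II)] The number $\rho$ is finite, $\nu$ is trivial on $C_j$ and on the entries of $\eta_j$, and the Euler derivations preserve the valuation ring of $Y_j$.
\end{itemize}
\end{proposition}

\subsection{The case when $\rho$ is finite}
In this case $\nu$ is proportional to $v$ on $\cF$, and all the functions in $\cN$ vanish at $v$. If $\nu$ is trivial on $A_j$, then (I) holds. So we may assume \eqref{eq:g}, and we prove (II). The place $v$ is trivial on $\cK$ and on the monomials. It is also trivial on $C_j$, because the valuation of a nonzero element of $C_j$ is finite and is divisible by an infinite $q$.

By (N4), the element $t-t(v)$ is a uniformizer for $\bL(z)$ whenever $z\in\cK F(y)$. For $i\neq j$, the minimal polynomial over $F_i$ of an element of $A_i$ has $v$-integral coefficients and unit discriminant. So, by \eqref{eq:Y}, every element of the field $Y=\cK Y_j$ is unramified over $\bL$ at $v$. The field $Y$ is stable under the $D_r$, which act on it as the usual Hasse derivatives of Laurent series in $t-t(v)$. Let $O$ be its valuation ring. Then $D_rO\subseteq O$, and
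\begin{equation}\label{eq:pole}
v(D_{p^e}z)=v(z)-p^e\quad\text{if $z\in Y$, $v(z)<0$, and $e$ is large.}
\end{equation}

Let $\partial$ be the Euler derivation of an entry of $\xi_j$, and let $\mathfrak b$ be the $O$-module generated by $\partial O$. The valuation ring $O'$ of $\kappa(t)Y_j$ is divisorial, so it is a localization of a finitely generated $C_j$-algebra. The ring $O$ is a union of localizations of \'etale $O'$-algebras. Hence $\mathfrak b$ is generated by $\partial O'$ and is a fractional ideal. Since $\partial$ commutes with the $D_r$, the module $\mathfrak b$ is stable under them. Now \eqref{eq:pole} shows that $\mathfrak b\subseteq O$.

For $j=0$ we must also treat $t\,\partial/\partial t$. On $A_0$ we have
\begin{equation}\label{eq:D1}
D_1=\frac{\partial}{\partial t}+\sum_{z\text{ in }\xi_0}\frac{D_1z}{z}\,z\frac{\partial}{\partial z},
\end{equation}
and $D_1z/z\in\cK$. So $t\,\partial/\partial t$ preserves $O$ as well. This proves (II).

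\subsection{The case when $\rho$ is infinite}
We prove (I). We may assume that $\nu$ is nontrivial on some $A_j$. By \eqref{eq:D} and (N4), all the $D_r$ are contracting on $\cK F(y)$.

\smallskip\noindent\textbf{Step 1: $\nu$ is a Gauss valuation.}
We claim that on $F$ the valuation $\nu$ is a Gauss extension of its restriction to $\prod_jC_j$. That is, the valuation of a polynomial in the entries of the $\eta_j$ is the least valuation of its terms. This property persists under algebraic extension of the coefficient field. So it suffices to check it over the field generated by $\kappa$ and the $w_j$.

If $\nu$ is monomial, the claim is clear. Otherwise \eqref{eq:g} holds for some $j$. As $D_r$ is contracting, $g$ divides $D_rg$. The support of $D_rg$ lies in that of $g$, so the quotient is a scalar. Therefore all the terms $\tau$ of $g$ have the same series $\theta(\tau)/\tau$, and their ratios are constants. By condition (iii), $g$ is a unit times an element of $\kappa[w_j^{\pm1}]$. The claim follows. In particular, the Euler derivations are contracting on $F$.

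\smallskip\noindent\textbf{Step 2: tame extensions.}
Let $F^t\subset\cF$ and $F_j^t\subset A_j$ be the ramification fields of $F$ and $F_j$ with respect to $\nu$. These are the maximal tame extensions of the henselizations. The groups $I_j=\Gal(A_j/F_j^t)$ are pro-$p$, and $\cK\subseteq F_0^t$ and $F_j^t\subseteq F^t$. The field $F^t$ is stable under the $D_r$ and the Euler derivations.

These operators are contracting on $F^t$. To see this, let $O$ be the valuation ring of $\cF$. The assertion for the $D_r$ says that $\theta(z)\in zO[[T]]$, and it holds on $F$. The valuation ring of the inertia field is a union of localizations of \'etale algebras over that of $F$, so $\theta$ maps it into $O[[T]]$. The inertia field has the same value group as $F$, so the assertion holds on it. Finally, $F^t$ has a valuation basis over the inertia field consisting of radicals of order prime to $p$, and $1+TO[[T]]$ is closed under such radicals. For a derivation $\partial$, argue in the same way with the map $z\mapsto z+T\partial z$ modulo $T^2$.

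It now suffices to prove that $y\in\prod_jF_j^t$, since then $Y_j\subseteq F_j^t$.

\smallskip\noindent\textbf{Step 3: an Artin--Schreier equation.}
For a subfield $E\subseteq\cF$, let $\gr E$ be the graded ring attached to $\nu$, and write $\bar z$ for the leading form of $z$. Let $\fc_j$, $\fG_j$, and $\fG$ be the fraction fields of $\gr C_j$, $\gr F_j^t$, and $\gr F^t$. The field $\fc_j$ is perfect. By Step 1 and tameness, $\fG_j$ is separable algebraic over the purely transcendental extension $\fc_j(\bar\eta_j)$. By Step 2, the $D_r$ and the Euler derivations act on $\fG$.

Suppose that $y\notin\prod_jF_j^t$. Then the stabilizer of $y$ in the pro-$p$ group $\prod_jI_j$ lies in the kernel of a character of order $p$. So $F^t[y]$ contains an element $z$ with
$$z^p-z=f=\sum_jf_j,\qquad f_j\in F_j^t,$$
where not all the $f_j$ have the form $a^p-a$ with $a\in F_j^t$.

We may assume that each $f_j$ is either zero, or has $\nu(f_j)<0$ and a leading form that is not a $p$-th power in $\fG_j$. For this we use the generalized stability theorem \cite[Theorem~1.1]{Ku}: a valued function field without transcendence defect over a defectless field is defectless. By Step 1, it applies to $F_j/C_j$. Suppose that $a^p-a=f_j$ and $a\notin F_j^t$. Choose a finite extension $E\subset F_j^t$ of the henselization of $F_j$ that contains $f_j$. Since $E(a)/E$ is defectless, we can subtract an element of $E$ from $a$ so that $\bar a\notin\gr E$. We have $\nu(a)<0$, since otherwise $a$ would be unramified. So $\bar f_j=\bar a^p$, and $\bar a$ is inseparable over the fraction field of $\gr E$. Hence $\bar a\notin\fG_j$, as required.

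Choose $j$ so that $\nu(f_j)$ is minimal, taking $j\neq0$ if possible. Since $z\in F^t[y]$, the valuations of the coefficients of $\theta(z)$ have an infimum $\beta>-\infty$. The equation $\theta(z)^p-\theta(z)=\theta(f)$ gives $p\beta\geq\min(\beta,\nu(f_j))$. Therefore
\begin{equation}\label{eq:beta}
\nu(D_rz)\geq\nu(f_j)/p>\nu(f_j)\quad\text{for all }r.
\end{equation}
The same equation shows, by induction on $r$, that $D_rz\in F^t$ for $r\geq1$.

Let $\partial$ be the Euler derivation of an entry of $\xi_j$. We have $\partial z=-\partial f_j$, and so $D_r\partial f_j=-\partial D_rz$. By \eqref{eq:beta} and Step 2, this element has valuation greater than $\nu(f_j)$ when $r\geq1$. Thus $b=\partial\bar f_j\in\fG_j$ satisfies $\theta(b)=b$.

\smallskip\noindent\textbf{Step 4: $\partial b=0$.}
The subfield $E=\fc_j\cK(\bar\xi_j)$ of $\fG$ is stable under the $D_r$. So the minimal polynomial of $b$ over $E$, which is separable, has coefficients fixed by $\theta$. If $j\neq0$, these coefficients lie in $\fc_j(\bar\xi_j)$, because $\cK$ and $\fG_j$ are linearly disjoint over $\kappa$. Put $\fc=\fc_j$ if $j\neq0$, and $\fc=\fc_0\cK$ if $j=0$. Since $\partial$ kills $\fc$, it is enough to show that every element of $\fc(\bar\xi_j)$ fixed by $\theta$ lies in $\fc$.

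Write such an element as $P/Q$, with coprime Laurent polynomials $P$ and $Q$. From $Q\,\theta(P)=P\,\theta(Q)$ we see that $P$ divides every $D_rP$. As in Step 1, the series $\theta(P)/P=\theta(Q)/Q$ has scalar coefficients, and all the terms $\tau$ of $P$ and $Q$ have the same series $\theta(\tau)/\tau$. Let $\lambda$ be the difference of the exponents of two such terms. Then
$$\theta(\xi_j^\lambda)/\xi_j^\lambda=\theta(c)/c\quad\text{for some }c\in\fc^*,$$
and the left side lies in $\cK[[T]]$. If $j\neq0$, then $\theta(c)=c$, so $\xi_j^\lambda\in C$. If $j=0$, we specialize the finitely many elements of $\fc_0$ that occur in $c$ to elements of $\kappa$. This gives the same identity with $c\in\cK^*$, so $\xi_0^\lambda\in\cK^*C^*$. In both cases condition (iii) forces $\lambda=0$. Hence $P/Q\in\fc$.

\smallskip\noindent\textbf{Step 5: conclusion.}
By Step 4, we have $\partial\bar f_j=\partial^p\bar f_j=\partial^{p-1}b=0$ for the Euler derivation of every entry of $\xi_j$. If $j=0$, then $\nu(f_i)>\nu(f_0)$ for all $i\neq0$. In that case $D_1f=-D_1z$ and \eqref{eq:beta} give $D_1\bar f_0=0$, and \eqref{eq:D1} shows that $\partial/\partial t$ also kills $\bar f_0$. Since $\bar\eta_j$ is a $p$-basis of $\fG_j$, it follows that $\bar f_j$ is a $p$-th power in $\fG_j$. This contradicts Step 3, and Proposition~\ref{prop:euler} is proved.

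\subsection{Cartier operators and small elements}
Fix $j$ and write $\eta=\eta_j$. For $e\geq1$, and for $\lambda$ with entries in $\{0,\ldots,p^e-1\}$, define operators $\Lambda_{e,\lambda}$ and $\pi_{e,\lambda}$ on $Y_j$ by
$$z=\sum_\lambda\pi_{e,\lambda}z,\qquad\pi_{e,\lambda}z=\eta^\lambda(\Lambda_{e,\lambda}z)^{p^e}.$$
The $\Lambda_{e,\lambda}$ are exactly the products of $e$ operators of the form $\Lambda_{1,\lambda}$. They preserve every intermediate field of $Y_j/F_j$. If $\partial_i$ are the Euler derivations of the entries of $\eta$, then
$$\pi_{1,\lambda}=\prod_i\bigl(1-(\partial_i-\lambda_i)^{p-1}\bigr).$$
By iteration we obtain the following two statements.
\begin{itemize}
\item In case (I) of Proposition~\ref{prop:euler}, every $\pi_{e,\lambda}$ is contracting on $Y_j$.
\item In case (II), every $\Lambda_{e,\lambda}$ and $\pi_{e,\lambda}$ preserves the valuation ring of $Y_j$.
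\end{itemize}

Our first use of these operators is to identify the small algebraic functions of a free tuple.

\begin{lemma}\label{lem:small}
Let $x$ be free of height $O(H)$, let $\bb\in\{\bk,\bK\}$, and let $s\in\Omega^*$ be algebraic over $\bb(x)$. Suppose that $sm$ is small for some $m\in\cU$. Then some positive power of $s$ is the product of an element of $Z=Z_{\bb}(x)$ and a monomial in $x$. In particular, if $s$ is small, then $s\in Z$.
\end{lemma}
\begin{proof}
We treat $\bb=\bk$ by induction on the length of $x$, for all $H$ at once. The case $\bb=\bK$ then follows by one more application of the inductive step. The empty tuple is trivial. We may replace $s$ by a $p$-power and assume that it is separable over $\bb(x)$.

Suppose that $\bb=\bk$ and that $x$ consists of constants. Write $x=x_1^q$ with $q$ maximal. Then $s=s_1^q$ with $s_1$ separable over $\bk(x_1)$. Write $m=m_0m_1^q$ as in Lemma~\ref{lem:basic}(c). The number $H/q$ is infinite, and $h(s_1m_1)=o(H/q)$. So we may replace $(x,s,m,H)$ by $(x_1,s_1,m_1,H/q)$.

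We may thus assume that $x=(\xi,w)$ is the only nonempty member $x_j$ of an adapted system, and that the lemma is known for $w$ over $\bk$. We have $s\in\Omega_H$, so we can take $y=s$ above, with $Y_j=F_j(s)$. Add to $\cN$ the function $|v(sm)|$ and the indicator function of the zeros and poles of $m$. Then $\nu(s)=0$ in case (II). So in both cases $\nu(\pi_{e,\lambda}s/s)\geq0$. By Lemma~\ref{lem:typical}(a), all the elements $\pi_{e,\lambda}s/s$ are small.

Let $U$ be a tuple of variables. The substitution $\eta\mapsto\eta(1+U)$ extends uniquely to $Y_j$, and it sends $s$ to a power series $s\,\sigma(U)$. Modulo the $p^e$-th powers of the variables, we have
$$\sigma(U)\equiv\sum_\lambda(1+U)^\lambda\,\pi_{e,\lambda}s/s.$$
Hence $\sigma$ has small coefficients.

Let $P(X,W)\in C_j[X,W]$ be irreducible with $P(\eta,s)=0$. Then $P(\eta(1+U),sW)$ is irreducible over $\Omega$, and it vanishes at $W=\sigma(U)$. Among polynomials of its degree, this vanishing determines it up to a scalar. The vanishing is a system of linear equations with small coefficients, so the polynomial is proportional to one with small coefficients. It follows that the terms $\tau=c\,\eta^\lambda s^i$ of $P(\eta,s)$ have small ratios. Dividing by a term with $i=0$, we may assume that all these terms are small.

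Any small element $c\,\eta^\lambda$ with $c\in C_j^*$ lies in $Z$. Indeed, by the lemma for $w$, a power of it is an element of $Z$ times a monomial, and that monomial must be small.

Fix a term $\tau_0=c_0\eta^{\lambda_0}s^{i_0}$ with $i_0>0$, and let $r$ be an $i_0$-th root of $\tau_0$. For a term $\tau$ of degree $i$ in $s$, the element $\tau^{i_0}/\tau_0^i$ is small and has the form $c\,\eta^\lambda$. So $\tau\in Zr^i$. The terms of any one degree $i$ have a nonzero sum. Thus $\sum\tau=0$ is a nontrivial equation for $r$ over $Z$, and $\tau_0\in Z$. Finally, the element $c_0\eta^{\lambda_0}m^{-i_0}=\tau_0/(sm)^{i_0}$ is small, so the lemma for $w$ applies to $c_0$. Since $s^{i_0}=\tau_0/(c_0\eta^{\lambda_0})$, we are done.
\end{proof}

We also need a semilinear form of Levitzki's theorem.

\begin{lemma}\label{lem:nil}
Consider finitely many $p^{-1}$-linear operators on a finite-dimensional vector space $W$ over a perfect field. If every nonempty product of them is nilpotent, then every sufficiently long product is zero.
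\end{lemma}
\begin{proof}
Suppose not. By K\"onig's lemma there is an infinite sequence $\Lambda_1,\Lambda_2,\ldots$ of the operators such that all the products $P_{ij}=\Lambda_{j-1}\cdots\Lambda_i$ are nonzero. By Ramsey's theorem, we can restrict $i<j$ to an infinite set on which $P_{ij}$ has constant rank $r>0$. On this set the kernel $N_i$ of $P_{ij}$ depends only on $i$, the image $V_j$ depends only on $j$, and $V_j\cap N_j=0$. For $i<j$ we have $V_j\cap N_i\neq0$, because $P_{ij}$ is nilpotent. So the wedge pairings between the lines $\det V_j$ and $\det N_i$ form an infinite triangular matrix with nonzero diagonal. This is impossible, since $\bigwedge^rW$ has finite dimension.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:descent}]
We show that $Y_j\subseteq B_j$. Write $Y_j=F_j(z_0)$ with $z_0$ integral over $C_j[\eta]$. Let $V$ be the $C_j$-span of $z_0$ and all the $\Lambda_{e,\lambda}z_0$.

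The space $V$ has finite dimension, by Christol's argument. Since $z_0$ is separable, there is a relation $a_0z_0=\sum_{i=1}^ma_iz_0^{p^i}$ with $a_i\in C_j[\eta]$ and $a_0\neq0$. Then $g=z_0/a_0$ satisfies $g=\sum_{i=1}^mb_ig^{p^i}$ with $b_i\in C_j[\eta]$. Let $E$ bound the degrees of $a_0$ and the $b_i$. The sums $\sum_{i=0}^mc_ig^{p^i}$ with $\deg c_i\leq E$ form a finite-dimensional space. It contains $z_0$ and is stable under the $\Lambda_{1,\lambda}$, so it contains $V$.

Suppose that $0\neq z\in V$ is fixed by some $\Lambda_{e,\lambda}$, and put
$$s=\eta^\lambda z^{p^e-1}=\pi_{e,\lambda}z/z.$$
In case (I), we have $\nu(s)\geq0$ because $\pi_{e,\lambda}$ is contracting. In case (II), the element $z_0$ is integral at $\nu$, hence so is all of $V$, and again $\nu(s)\geq0$. By Lemmas~\ref{lem:typical}(a) and~\ref{lem:small}, we have $s\in Z_{\bb_j}(x_j)$. Therefore $z\in B_j$.

The subspace $V_0=V\cap B_j$ is stable under the operators, because $Y_j\cap B_j$ is an intermediate field of $Y_j/F_j$. Each $\Lambda_{e,\lambda}$ splits $V$ into a part on which it is nilpotent and a part on which it is bijective. As $C_j$ is algebraically closed, the second part is spanned by fixed vectors, so it lies in $V_0$. Hence every $\Lambda_{e,\lambda}$ is nilpotent on $V/V_0$. By Lemma~\ref{lem:nil}, for large $e$ we have $\Lambda_{e,\lambda}z_0\in V_0$ for all $\lambda$. Thus $z_0=\sum_\lambda\eta^\lambda(\Lambda_{e,\lambda}z_0)^{p^e}$ lies in $B_j$.
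\end{proof}

\subsection{Induction on the order of magnitude}\label{subsec:levels}
Let $u\in\cU^n$ be free. Let $A$ be the algebraic closure of $\bK(u)$. Let $R$ be the field generated by $\bar\bK$ and all the roots of the entries of $u$.

Put $M_0=\Z^n$ and $M_1=\{a:\ u^a\in\bK^*C^*\}$. After multiplying $u$ by a point of $(\bK^*)^n$, which does not change $A$ or $R$, we may assume that $u^a\in C$ for all $a\in M_1$. Put $q_0=1$ and $u_0=u$. For $j\geq1$ with $M_j\neq0$, let $q_j$ be maximal such that $u^a$ is a $q_j$-th power for all $a\in M_j$. Define
$$u_j^a=(u^a)^{1/q_j}\quad(a\in M_j),\qquad M_{j+1}=\{a\in M_j:\ u_j^a\in C\}.$$
The $M_j$ are saturated and decrease strictly for $j\geq1$, so the process stops. Each ratio $q_{j+1}/q_j$ is infinite.

The heights $h(u_j^a)$, for $0\neq a\in M_j$, are infinite. For each $H$, the set
$$M_j(H)=\{a\in M_j:\ h(u_j^a)=O(H)\}$$
is a saturated sublattice. So these heights have only finitely many orders of magnitude. We represent them by $H_1,\ldots,H_s$, with $H_l=o(H_{l+1})$, and we put $H_0=1$. Let $J_l$ be the set of $j$ such that $M_j(H_l)\neq M_j(H_{l-1})$. Let $x_{j,l}$ be the tuple of the $u_j^a$, where $a$ runs over a basis of $M_j(H_l)$.

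\begin{proposition}\label{prop:main}
Suppose that for each $l$ the concatenation of the $x_{j,l}$, for $j\in J_l$, is free. Then $A\cap\Omega_{H_1}\subseteq R$.
\end{proposition}
\begin{proof}
Let $A_{j,l}$ be the algebraic closure of $\bb_j(u^a:\ a\in M_j(H_l))$. Put $R_l=R\prod_jA_{j,l}$. These fields are Galois over $R$, with $R_0=R$ and $R_s=A$. The group $\Gal(\Omega/\Omega_{H_l})$ fixes $R_{l-1}$. Indeed, $R_{l-1}$ is generated by $R$ and by $q_j$-th powers of elements of height $O(H_{l-1})$.

We claim that every $g\in\Gal(R_l/R_{l-1})$ is induced by an element of $\Gal(\Omega/\Omega_{H_l})$. With suitable bases, the tuples $x_{j,l}$ for $j\in J_l$ form an adapted system for $H=H_l$. Here $w_j$ corresponds to $M_j(H_l)\cap M_{j+1}$, and we add an empty tuple $x_0$ if $0\notin J_l$.

For $j\in J_l$, the map $\phi_j(z)=z^{q_j}$ is an isomorphism from $\bar A_j$ onto $A_{j,l}$. It sends $Z_{\bb_j}(x_{j,l})$ onto $A_{j,l-1}$, and it sends roots of monomials into $R$. It sends the algebraic closure of $\bk(w_j)$ into $A_{j+1,l-1}$, since
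$$M_j(H_l)\cap M_{j+1}\subseteq M_{j+1}(H_{l-1}).$$
So $\phi_j(B_j)\subseteq R_{l-1}$, and $\phi_j^{-1}g\phi_j\in\Gal(\bar A_j/B_j)$. By Proposition~\ref{prop:descent}, a single $\sigma\in\Gal(\Omega/\Omega_{H_l})$ induces all of these automorphisms. Since $\sigma$ commutes with $\phi_j$, it agrees with $g$ on $A_{j,l}$ for $j\in J_l$. These fields generate $R_l$ over $R_{l-1}$, so the claim holds.

By induction on $l$, the group $\Gal(\Omega/\Omega_{H_1})$ maps onto $\Gal(R_l/R)$. Taking $l=s$ proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
Suppose that the theorem fails for some $\Delta$. For each $N$, choose a counterexample $(k_N,K_N,S_N,f_N,u_N)$. We may assume that $n$ is independent of $N$. A nonconstant function $t\in K_N$ of least degree is separating and has degree at most $\Delta+1$. So we can embed $K_N$ in $k_N(t)^{\sep}$, with bounded degree and bounded different. In the ultraproduct we obtain $f\in\bK[X,Y]$ and $u\in\cU^n$. The polynomial $f$ is separable in $Y$, and it inherits (NR) or (PB) from the $f_N$.

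Let $a=\sum_iq_i'a_i$ be a nonzero finite sum with $a_i\in\Z^n$. We claim that $u^a\notin\cM$. Otherwise, take the norm down to $K_N$ of the identity expressing $u^a\in\cM$. This gives Frobenius relations of bounded complexity for almost all the $u_N$, a contradiction.

In particular $u$ is free. By Proposition~\ref{prop:prox}, the polynomial $f(u,Y)$ is separable of degree $\deg_Yf$. Moreover, the hypothesis of Proposition~\ref{prop:main} holds. Indeed, suppose that $\prod_ju_j^{a_j}\in\cM$, with $a_j\in M_j$ not all zero. Let $q$ be the largest $q_j$. Then $u^a\in\cM$ for $a=\sum_j(q/q_j)a_j$. This vector is nonzero, because the $q_j$ have different orders of magnitude. So we have contradicted the claim.

Next we show that $\mu_N(u_N)=O(H_1)$. Choose $j$ and $a\neq0$ with $h(u_j^a)\asymp H_1$. In terms of the original point $u$, we have $\beta u^a=(u_j^a)^{q_j}$ for some $\beta\in\bK^*$. Take the norm from $K_N(\beta)$ to $K_N$. We find that $\alpha u^{ba}$ is the $q_j$-th power of an element of degree $O(H_1)$, where $b\geq1$ and $\deg\alpha$ are bounded. This gives the bound. Consequently, every element of $\Omega$ that lies in extensions $L_N/K_N$ with $\delta(L_N/K_N)<\mu_N(u_N)/N$ belongs to $\Omega_{H_1}$.

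If (a) fails for almost all $N$, then $f(u,Y)$ has a root in $A\cap\Omega_{H_1}$. If (b) fails for almost all $N$, then it has a proper monic factor with coefficients in $A\cap\Omega_{H_1}$. By Proposition~\ref{prop:main}, this root or factor is defined over $\bar\bK(u^{1/m})$ for some $m$. As $u$ is algebraically independent over $\bK$, this contradicts (NR) or (PB). \qed

\subsection{Proof of Corollary~\ref{cor:A}}
Let $y_i$ and $y'_j$ be the roots of $f$ and $g$ in an algebraic closure of $K(X,X')$. Choose $c\in K$ so that the elements $y_i+cy'_j$ are distinct, and put
$$G(X,X',Y)=\prod_{i,j}(Y-y_i-cy'_j).$$
A product of irreducible varieties over $\bar K$ is irreducible, so $G$ satisfies (PB). By Theorem~\ref{thm:A}(b), the polynomial $G(u,u',Y)$ is irreducible over $K$. Its root $s+cs'$ therefore has degree $\deg_Yf\cdot\deg_Yg$. \qed

\section{Proof of Theorem~\ref{thm:B} and Corollary~\ref{cor:B}}\label{sec:B}

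\subsection{Proof of Theorem~\ref{thm:B}}
We first pass to the function field of a curve. Let $z_1,\ldots,z_r$ be a transcendence basis of $K$ over $\bF_p$. Let $k$ be the algebraic closure of $\bF_p(a_i,b_i:\ 1\leq i\leq r)$, where the $a_i$ and $b_i$ are variables. The map $z_i\mapsto a_i+b_it$ extends to an embedding of $K$ in a finite extension of $k(t)$.

An element of $K\cap k$ is algebraic over the tuple $(a_i+b_it)_i$. Applying $t\mapsto t+1$, it is also algebraic over $(a_i+b_it+b_i)_i$. These two tuples are algebraically independent, so the element is algebraic over $\bF_p$. We may therefore assume that $K$ is the function field of a curve over $k$, and that the entries of $\gamma$ are multiplicatively independent modulo $k^*$. Choose a new separating element $t$ if necessary, and use Section~\ref{sec:units} with $k_N=k$.

Suppose that the theorem fails. There are only countably many $p$-nested sets. So we can choose exceptional integers $m_N$ that avoid the first $N$ of them. Let $m$ be the resulting nonstandard integer, and put $u=\gamma^m$. It is enough to check that $u$ is free and satisfies the hypothesis of Proposition~\ref{prop:main}. Indeed, the ultrapower of $K$ lies in $\Omega_{H_1}$, so we then reach a contradiction as in the proof of Theorem~\ref{thm:A}.

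Suppose that $u^a\in\cM$ for some $a\neq0$. Apply a place $v$ with $v(\gamma^a)\neq0$. We find that $m=\sum_ic_ip^{e_i}$, with $c_i\in\Q$ and nonstandard integers $e_i$ of either sign. The terms with $e_i$ negative and infinite add up to an infinitesimal number with bounded denominator, hence to zero. So $m$ lies in a $p$-nested set, which is false. Thus $u$ is free.

If $M_1=0$, there is nothing more to check. Otherwise $\beta\gamma^{am}\in C$ for some $a\neq0$ and some $\beta\in\bK^*$. Applying a place as before, we find $m_0\in\Z_{(p)}$ such that $m\equiv m_0$ modulo $p^e$ for every finite $e$. Let $b$ be the denominator of $m_0$. Write $b(m-m_0)=qm'$, where $q$ is infinite and $m'$ is a nonstandard integer prime to $p$. Then
$$u=\gamma^{m_0}\,(\gamma^{1/b})^{qm'}.$$
Hence $M_1=\Z^n$, $q_1\asymp q$, and $M_2=0$. For all $a\neq0$ we have $h(u_0^a)\asymp|m|$ and $h(u_1^a)\asymp|m|/q$. So each $J_l$ has one element, and the hypothesis of Proposition~\ref{prop:main} follows from the freeness of $u$. \qed

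\subsection{Proof of Corollary~\ref{cor:B}}
Enlarge $K$ so that it contains the characteristic roots, and discard finitely many terms. The binomial coefficients $\binom mi$ are periodic in $m$ modulo $p$. So, for a suitable modulus $Q$ and each residue $r$, we have
$$a_{Qm+r}=P_r(\gamma^m),$$
where $P_r$ is a Laurent polynomial over $K$ and $\gamma$ has multiplicatively independent entries. If some $P_r(X^N)$ is the $d$-th power of a Laurent polynomial over $\bar K$, then (i) holds.

Otherwise each $Y^d-P_r(X)$ is separable and satisfies (NR), once we clear denominators with the $d$-th power of a monomial. Theorem~\ref{thm:B} applies to it. The image of a $p$-nested set under $m\mapsto Qm+r$ lies in a $p$-nested set, and so does each discarded index. Thus (ii) holds. \qed

\section{An addendum to Theorem~\ref{thm:A}}\label{sec:add}

We return to the function field of a curve, and justify the claim that Frobenius relations are rare.

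\begin{proposition}
Let $\Gamma\subset(\cO_S^*)^n$ be a finitely generated group of rank $r$ such that $\Gamma\cap(k^*)^n$ is finite. Suppose that no nontrivial monomial maps $\Gamma$ into $k^*$. Then the number of $u\in\Gamma$ that have $\max_i\deg u_i\leq H$ and satisfy a Frobenius relation of complexity $N$ is $O(H^{r-1}(\log H)^{2N})$.
\end{proposition}
\begin{proof}
Take the part of the divisor supported on $S$ on both sides of the relation. This gives an equation $\sum_{i=1}^{2N}p^{g_i}E_i=0$ in $\Z^S$, where $g_1\leq\cdots\leq g_{2N}$. Each $E_i$ is either the divisor of some $u^{a}$ with $|a|\leq N$, or lies in a fixed finite set. So each $E_i$ has size $O(H)$.

Suppose that $g_{i+1}-g_i$ exceeds $\log_pH$ by a large enough constant. Then the sum of the first $i$ terms is divisible by $p^{g_{i+1}}$ and is smaller than $p^{g_{i+1}}$, so it vanishes. The equation splits in two, and in one of the two parts the total exponent of $u$ is nonzero. Repeat this, and then divide by a power of $p$. We may assume that $0\leq g_i=O(\log H)$ for all $i$.

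This leaves $O((\log H)^{2N})$ equations. Each is a nontrivial affine linear condition on $\Gamma/\Gamma_{\mathrm{tors}}\cong\Z^r$, and so has $O(H^{r-1})$ solutions in a box of size $O(H)$.
\end{proof}

\begin{thebibliography}{BDHS}

\bibitem[AB]{AB} B.~Adamczewski and J.~P.~Bell, \emph{On vanishing coefficients of algebraic power series over fields of positive characteristic}, Invent. Math. \textbf{187} (2012), 343--393.

\bibitem[BN]{BN} J.~P.~Bell and K.~D.~Nguyen, \emph{Some finiteness results on monogenic orders in positive characteristic}, arXiv preprint, 2015.

\bibitem[BDHS]{BDHS} I.~Ben Yaacov, P.~Destic, E.~Hrushovski, and M.~Szachniewicz, \emph{Globally valued fields: foundations}, arXiv preprint, 2024.

\bibitem[BM]{BM} W.~D.~Brownawell and D.~W.~Masser, \emph{Vanishing sums in function fields}, Math. Proc. Cambridge Philos. Soc. \textbf{100} (1986), 427--434.

\bibitem[CT]{CT} L.~Capuano and A.~Turchet, \emph{Lang--Vojta conjecture over function fields for surfaces dominating $\bG_m^2$}, arXiv:1911.07562.

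\bibitem[Ch]{Ch} G.~Christol, \emph{Ensembles presque p\'eriodiques $k$-reconnaissables}, Theoret. Comput. Sci. \textbf{9} (1979), 141--145.

\bibitem[CZ1]{CZ08} P.~Corvaja and U.~Zannier, \emph{Some cases of Vojta's conjecture on integral points over function fields}, J. Algebraic Geom. \textbf{17} (2008).

\bibitem[CZ2]{CZ13a} P.~Corvaja and U.~Zannier, \emph{Algebraic hyperbolicity of ramified covers of $\bG_m^2$ (and integral points on affine subsets of $\mathbb P_2$)}, J. Differential Geom. \textbf{93} (2013).

\bibitem[CZ3]{CZ13b} P.~Corvaja and U.~Zannier, \emph{Greatest common divisors of $u-1$, $v-1$ in positive characteristic and rational points on curves over finite fields}, J. Eur. Math. Soc. \textbf{15} (2013).

\bibitem[De]{De} H.~Derksen, \emph{A Skolem--Mahler--Lech theorem in positive characteristic and finite automata}, Invent. Math. \textbf{168} (2007), 175--224.

\bibitem[DM]{DM} H.~Derksen and D.~Masser, \emph{Linear equations over multiplicative groups, recurrences, and mixing I}, Proc. Lond. Math. Soc. \textbf{104} (2012), 1045--1083.

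\bibitem[FMZ]{FMZ} C.~Fuchs, V.~Mantova, and U.~Zannier, \emph{On fewnomials, integral points, and a toric version of Bertini's theorem}, J. Amer. Math. Soc. \textbf{31} (2018), 107--134.

\bibitem[GH+]{GHM} F.~Gandini, M.~Hering, D.~Maclagan, F.~Mohammadi, J.~Rajchgot, A.~K.~Wheeler, and J.~Yu, \emph{Toric and tropical Bertini theorems in positive characteristic}, arXiv:2111.13214.

\bibitem[Ga]{Gao} G.~Gao, \emph{A complete proof of the geometric Bombieri--Lang conjecture for ramified covers of abelian varieties}, arXiv:2511.17010.

\bibitem[GNSW]{GNSW} J.~Guo, K.~D.~Nguyen, C.-L.~Sun, and J.~T.-Y.~Wang, \emph{Vojta's abc conjecture for algebraic tori and applications over function fields}, Adv. Math. (2025).

\bibitem[GSW]{GSW} J.~Guo, C.-L.~Sun, and J.~T.-Y.~Wang, \emph{On Pisot's $d$-th root conjecture for function fields and related GCD estimates}, arXiv:2010.01896.

\bibitem[Hr]{Hr} E.~Hrushovski, \emph{The Mordell--Lang conjecture for function fields}, J. Amer. Math. Soc. \textbf{9} (1996), 667--690.

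\bibitem[Ku]{Ku} F.-V.~Kuhlmann, \emph{Elimination of ramification I: the generalized stability theorem}, Trans. Amer. Math. Soc. \textbf{362} (2010), 5697--5727.

\bibitem[MS]{MS} R.~Moosa and T.~Scanlon, \emph{$F$-structures and integral points on semiabelian varieties over finite fields}, Amer. J. Math. \textbf{126} (2004), 473--522.

\bibitem[XY]{XY} J.~Xie and X.~Yuan, \emph{The geometric Bombieri--Lang conjecture for ramified covers of abelian varieties}, arXiv:2308.08117.

\bibitem[Za1]{Za00} U.~Zannier, \emph{A proof of Pisot's $d$th root conjecture}, Ann. of Math. \textbf{151} (2000), 375--383.

\bibitem[Za2]{Za10} U.~Zannier, \emph{Hilbert irreducibility above algebraic groups}, Duke Math. J. \textbf{153} (2010), 397--425.

\end{thebibliography}

\end{document}
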